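\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\He}{H^{\et}}
\newcommand{\Ha}{H^{\an}}
\newcommand{\QZ}{\bQ_\ell/\bZ_\ell}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ol}{\overline}
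\begin{document}

\title[Kato homology of singular local rings]
{Kato homology and class field theory for singular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute Kato homology over a complete local ring of characteristic $p$
with finite residue field, in every dimension and with all coefficients
$\bZ/m$. This proves the cohomological Hasse principle for such rings, and
extends Saito's unramified class field theory of two-dimensional local rings
to singular local rings of characteristic $p$ of any dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a complete noetherian local ring of prime characteristic $p$ whose
residue field is finite. Neither its dimension nor its singularities are
restricted. Let $X$ be a separated $A$-scheme of finite type. For $x\in X$
lying over $\mathfrak p\subset A$, put
$\delta(x):=\dim(A/\mathfrak p)+\operatorname{trdeg}(\kappa(x)/\kappa(\mathfrak p))$.
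For each integer $m>0$, Kato \cite{Ka} defined a complex $KC(X,\bZ/m)$,
\[
\dotsb\to\bigoplus_{\delta(x)=a}H^{a+1}(\kappa(x),\bZ/m(a))\to\dotsb\to
\bigoplus_{\delta(x)=0}H^1(\kappa(x),\bZ/m),
\]
whose homology in degree $a$ we write $KH_a(X,\bZ/m)$. Let $X^{\an}$ be the
set of pairs $(x,|\cdot|)$, where $x\in X$ and $|\cdot|$ is a real
non-archimedean absolute value on $\kappa(x)$ which is $\le1$ on $A$ and $<1$
on its maximal ideal. It is locally compact in the Berkovich topology. We prove
the following, where $\vee$ denotes the character group.

\begin{thm}\label{main}
For all $X$, $a$ and $m$, there is an isomorphism
\[
KH_a(X,\bZ/m)\simeq H^a_c(X^{\an},\bZ/m)^\vee .
\]
\end{thm}

The integer $m$ may be divisible by $p$, and resolution of singularities is
not assumed. The theorem yields the cohomological Hasse principle over $A$.

\begin{cor}\label{hasse}
\begin{enumerate}
\item If $X$ is regular, connected, proper over $A$ and not contained in its
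closed fibre, then $KC(X,\bZ/m)$ is acyclic.
\item Let $A$ be a domain, let $K$ be a finitely generated field over
$\Frac(A)$, and assume
$n:=\dim A+\operatorname{trdeg}(K/\Frac(A))\ge1$. Then the residue map
\[
H^{n+1}(K,\bZ/m(n))\longrightarrow\prod_vH^n(\kappa(v),\bZ/m(n-1))
\]
is injective, where $v$ ranges over the prime divisors on all normal
projective models of $K$ over $A$.
\end{enumerate}
\end{cor}

The proof follows the hypersurface section method of Jannsen and Saito
\cite{JS}, with two additions. The first replaces resolution of singularities.
We compactify a Galois cover equivariantly, multiply it by a curve on which
the group acts freely, and take the quotient. The result has a normal
crossings compactification, and the construction does not change the
cohomology of $X^{\an}$. The second is a Lefschetz theorem modulo $p$ with
support in the closed fibre (Lemma \ref{frob}). We prove it by differentiating
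a Frobenius equation with respect to the coefficients of the hypersurface.

\medskip
We now turn to class field theory. Assume that the punctured spectrum $U$ of
$A$ is connected and non-empty. Its closed points have local fields as residue
fields. Put
\[
SK_1(U):=\operatorname{Coker}\Big(\bigoplus_{\delta(x)=2}K_2(\kappa(x))
\to\bigoplus_{\delta(x)=1}\kappa(x)^\times\Big).
\]
The \emph{link} $\mathcal L\subset U^{\an}$ is the compact subspace on which
the maximum of $|\cdot|$ on the maximal ideal is $1/2$. We write
$H_a(\mathcal L,\bZ/m)$ for the dual of its sheaf cohomology.

\begin{cor}\label{cft}
For every $m$, the local reciprocity maps induce an exact sequence
\[
H_2(\mathcal L,\bZ/m)\to SK_1(U)/m\to\pi_1^{\mathrm{ab}}(U)/m\to
H_1(\mathcal L,\bZ/m)\to0 .
\]
\end{cor}

To see this, we use the homology theory $\He_*$ of \S\ref{sec2}. By its
definition $\He_2(U,\bZ/m)=H^1(U_{\et},\bZ/m)^\vee$. As $U$ has no point with
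$\delta=0$, the niveau spectral sequence and Lemma \ref{etale} give an exact
sequence
\[
KH_3(U,\bZ/m)\to SK_1(U)/m\to\pi_1^{\mathrm{ab}}(U)/m\to KH_2(U,\bZ/m)\to0 .
\]
At a closed point the middle map is, up to sign, the pairing of local duality
(the Artin--Schreier--Witt symbol for the $p$-part), so it is the reciprocity
map. Taking powers of absolute values gives
$U^{\an}\simeq\mathcal L\times\mathbb R$, and Theorem \ref{main} identifies
the outer terms.

For normal rings of dimension two, the Hasse principle for $\Frac(A)$ and the
class field theory are due to Saito \cite{Sai}. In higher dimension, regular
local rings were treated by Matsumi \cite{Ma}, Sato \cite{Sat} and Kerz--Zhao
\cite{KZ}. The use of the extreme row of the (co)niveau spectral sequence to
control the reciprocity map is as in \cite{Sat} and \cite{KZ}. For
$\dim A\le1$ and $p\nmid m$, the Kato homology of regular proper schemes was
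determined by Kerz and Saito \cite{KS}. We allow $\dim A=0$, because varieties
over finite fields occur as strata of the closed fibre; for their $p$-part in
low degrees, see \cite{JS}. A rational comparison of \'etale and topological
cohomology over fields is due to Berkovich \cite{Be2}. Local rings of mixed
characteristic are not treated in this paper.

\section*{Notation}

The ring $A$ is finite over some $R=\bF_p[[t_1,\dots,t_r]]$, so we replace $A$
by $R$. Put $\fm:=(t_1,\dots,t_r)$ and $S:=\Spec R$, with closed point $s$.
Let $\cS$ be the category of separated $S$-schemes of finite type. For
$X\in\cS$, let $\delta(X)$ be the maximum of $\delta$ on $X$. It equals
$\dim X$ if $X$ is proper. We call $X$ \emph{vertical} if it lies over $s$.
The schemes in $\cS$ are excellent, their Frobenius $F$ is finite, and
$[\kappa(x):\kappa(x)^p]=p^{\delta(x)}$. Differential forms are taken over
$\bF_p$, and $X_k$ means $X\otimes_{\bF_p}k$. We put
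$\bZ/p^\nu(a):=W_\nu\Omega^a_{\log}[-a]$. The prime $\ell$ may be equal to
$p$.

\begin{rem}\label{known}
We use the following known results.
\begin{enumerate}
\item For every field $\kappa$, we have
$K^M_a(\kappa)/m\simeq H^a(\kappa,\bZ/m(a))$ {\rm(\cite{BK}, \cite{Vo})}.
\item Let $\ell\ne p$ and $\Lambda=\bZ/\ell^\nu$. Then $\Lambda(r)[2r]$ is a
dualizing complex on $S$. For $f:U\to S$ in $\cS$ with $U$ regular, connected
and $\delta(U)=n$, we have $f^!\Lambda(r)[2r]=\Lambda(n)[2n]$. If $U$ is also
affine, then $(R^jf_*\Lambda)_{\ol s}=0$ for $j>n$
{\rm(Gabber; \cite{ILO}, XV--XVII)}.
\item For $X$ smooth and projective over a finite field and $i>0$, Frobenius
does not have the eigenvalue $1$ on the geometric cohomology
$H^i(\ol X,\bQ_\ell)$ {\rm(\cite{De}, and \cite{KM} for $\ell=p$)}.
\item For a noetherian henselian pair $(B,gB)$ with completion $\widehat B$,
the rings $B[1/g]$ and $\widehat B[1/g]$ have the same finite \'etale covers
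{\rm(\cite{El}, Th\'eor\`eme 5)}.
\item Let $\phi$ be a $p$-linear endomorphism of an artinian
$\kappa[[t_1,\dots,t_r]]$-module $N$, with $\kappa$ perfect. Then
$N_{\nil}:=\bigcup_j\ker\phi^j$ equals $\ker\phi^j$ for large $j$
{\rm(\cite{HS}, Proposition 1.11)}.
\item Over an infinite field, every finite group acts freely on some smooth
projective geometrically connected curve {\rm(Godeaux--Serre, \cite{Se})}.
\item For a noetherian scheme $T$ of finite dimension, the cdh-cohomological
dimension is at most $\dim T$ {\rm\cite{SV}}, and henselian valuation rings
give a conservative family of points of the cdh-site {\rm\cite{GK}}.
\end{enumerate}
\end{rem}

\section{Preliminaries on spaces of absolute values}\label{sec2}

For a quasi-compact separated scheme $T$, let $T^\beth$ be the compact
Hausdorff space of pairs $(x,|\cdot|)$ whose valuation ring has a centre on
$T$. For $T=\Spec B$ it consists of the multiplicative seminorms on $B$ bounded
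by $1$. Put $\Lambda:=\bZ/\ell^\nu$. For varieties in characteristic zero, a
comparison like (2) below is in \cite{MV}. The contraction in (3) goes back to
Berkovich \cite{Be} and Thuillier \cite{Th}.

\begin{lem}\label{beth}
\begin{enumerate}
\item If $T$ is the spectrum of a valuation ring, then
$R\Gamma(T^\beth,\Lambda)=\Lambda$.
\item If $T$ is noetherian of finite dimension, then
$R\Gamma(T_{\mathrm{cdh}},\Lambda)\simeq R\Gamma(T^\beth,\Lambda)$.
\item If $T\in\cS$ is regular and connected, then
$R\Gamma(T^\beth,\Lambda)=\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A filtered colimit of rings gives an inverse limit of compact spaces, and
hence a colimit in cohomology. So we may assume that the rank is finite. Then
$T^\beth$ is a point or a chain of closed intervals, one for each pair of
adjacent primes.

(2) An elementary Nisnevich square or an abstract blow-up square gives a map of
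compact pairs which is bijective on the open complements. This follows from
Hensel's lemma and from the valuative criterion, respectively. Thus
$T\mapsto R\Gamma(T^\beth,\Lambda)$ satisfies cdh-descent. Its stalks are
$\Lambda$ by (1) and Remark \ref{known} (7).

(3) By Zariski descent we may assume that $T=\Spec B$, where $B$ has a
$p$-basis $u_1,\dots,u_n$. The substitution $u_i\mapsto u_i+z_i$ extends to a
ring homomorphism $B\to B[[z]]$, $f\mapsto\sum_ID_I(f)z^I$. For $q=p^j$, the
operators $D_I$ with all entries of $I$ less than $q$ generate
$\operatorname{End}_{B^q}(B)$ over $B$. Hence for $f\ne0$ the elements
$D_I(f)$ generate the unit ideal. The seminorms
\[
|f|_\rho:=\max_I|D_I(f)|\,\rho^{|I|}\qquad(0\le\rho\le1)
\]
therefore contract $T^\beth$ to the trivial absolute value on $\Frac(B)$.
\end{proof}

Let $j:X\hookrightarrow\ol X$ be a dense open immersion in $\cS$ with $\ol X$
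proper. Put
\[
R\Gamma_c(X_{\et},\Lambda):=R\Gamma_{\ol X_s}(\ol X_{\et},j_!\Lambda).
\]
This is the total fibre of \'etale cohomology on the square formed by $\ol X$,
$\ol X-X$ and the complements of their closed fibres. The same total fibre for
$R\Gamma((-)^\beth,\Lambda)$ is $R\Gamma_c(X^{\an},\Lambda)$. \'Etale
cohomology satisfies cdh-descent by proper base change. So Lemma \ref{beth} (2)
gives a map
\[
\theta:\He_a(X,\Lambda):=H^a_c(X_{\et},\Lambda)^\vee\longrightarrow
\Ha_a(X,\Lambda):=H^a_c(X^{\an},\Lambda)^\vee .
\]
Both theories have proper push-forward and localization sequences, and $\theta$
respects them. Coefficients $\QZ$ are defined by the colimit over $\nu$. For
either theory $H$, let $H_j(x)$ be the colimit of $H_j(U)$ over the dense open
subsets $U\subset\ol{\{x\}}$. There is a niveau spectral sequence \cite{BO}
\begin{equation}\label{niveau}
E^1_{a,b}=\bigoplus_{\delta(x)=a}H_{a+b}(x)\Longrightarrow H_{a+b}(X).
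\end{equation}

\begin{lem}\label{top}
\begin{enumerate}
\item We have $\Ha_a(X,\Lambda)=0$ for $a>\delta(X)$.
\item Let $X$ be regular, connected and proper. Then $\Ha_*(X,\Lambda)$ is
$\Lambda$ in degree zero if $X$ is vertical, and is zero otherwise.
\item Let $U\in\cS$ be normal and integral. Let $Y^\circ$ be its normalization
in a finite normal extension of its function field, with automorphism group
$G$. Let $Z$ be a smooth projective geometrically connected curve with
$G$-action over a finite field $k$. Then
$(Y^\circ\times_{\bF_p}Z)/G\to U_k$ induces an isomorphism on $\Ha_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Removing the closed fibre lowers the dimension of a proper $S$-scheme. So (1)
follows from Lemma \ref{beth} (2) and Remark \ref{known} (7). Assertion (2)
follows from Lemma \ref{beth} (3).

In (3) the map of spaces is proper, so it suffices to show that its fibres are
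acyclic. The functor $(-)^{\an}$ commutes with quotients by finite groups, and
$Y^\circ/G\to U$ is finite and radicial. A fibre is therefore of the form
$Z'^{\an}/G_y$. Here $y\in(Y_k^\circ)^{\an}$ has stabilizer $G_y$, and $Z'$ is
the base change of $Z$ to the completed residue field of $y$. The Berkovich
curve $Z'^{\an}$ has good reduction and is contractible, so the fibre is
$\bQ$-acyclic. The fibre is also the analytification of the projective curve
$Z'/G_y$, so it has the homotopy type of a finite graph (\cite{Be}, Chapter 4).
This graph must be a tree.
\end{proof}

\section{\'Etale homology and Kato complexes}\label{sec3}

\begin{lem}\label{etale}
Put $\Lambda=\bZ/\ell^\nu$.
\begin{enumerate}
\item If $U\in\cS$ is affine, regular and connected, then
$\He_a(U,\Lambda)=0$ for $a<\delta(U)$.
\item Up to signs, the row $b=0$ of \eqref{niveau} for $\He$ is
$KC(X,\Lambda)$. The row $b=1$ is the Gersten complex with terms
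$K^M_a(\kappa(x))/\ell^\nu$, compatibly with change of $\nu$.
\item For $a=\delta(x)$, the group $\He_a(x,\Lambda)$ is the $\ell^\nu$-torsion
subgroup of $\He_a(x,\QZ)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (2), $\He_{a+1}(x,\QZ)=K^M_a(\kappa(x))\otimes\QZ$ is divisible, which gives
(3). If $\ell\ne p$, then Remark \ref{known} (2) and duality for $\bF_p$ give
$\He_a(X,\Lambda)=H^{2r+1-a}(X,f^!\Lambda(r))$. In particular
\begin{equation}\label{pd}
\He_a(U,\Lambda)=H^{2n+1-a}(U_{\et},\Lambda(n))
\end{equation}
for $U$ regular and connected with $\delta(U)=n$. Now (1) and the terms in (2)
follow from Remark \ref{known} (1), (2). The differentials are identified in
\cite{JSS}, \S3, applied to local embeddings of $X$ into smooth $S$-schemes.
We treat $\ell=p$ in three steps.

\medskip\noindent
{\bf Step 1.} Assume $\nu=1$. Let $\cR_X$ be the residual complex of
$f^!\Omega_S^r[r]$ in coherent duality \cite{Ha}, and $\cR(X)$ its complex of
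global sections. The trace of Frobenius is an endomorphism $C$ of $\cR_X$. The
term of homological degree $a$ is a sum of injective hulls $J(x)$ over the
points with $\delta(x)=a$. Embed $X$ near $x$ into a smooth $S$-scheme $P$, and
let $z_1,\dots,z_c$ be regular parameters of $\cO_{P,x}$. Then
$J(x)=H^c_x(P,\Omega_P^{a+c})$, and
\[
\eta\longmapsto\dlog z_1\wedge\dots\wedge\dlog z_c\wedge\eta
\]
identifies $\Omega^a_{\kappa(x)}$ with the socle of $J(x)$. On the socle, $C$
is the Cartier operator. On the quotient by the socle it is locally nilpotent,
since it lowers the order of every higher pole.

Let $I$ be the ideal of $\ol X-X$. For every $N\ge1$, Artin--Schreier theory
expresses $R\Gamma_c(X_{\et},\bF_p)$ as the fibre of $F-1$ on
$R\Gamma_{\ol X_s}(\ol X,I^N)$. By Grothendieck duality and local duality, its
dual is the cone of $C-1$ on $\operatorname{Hom}(I^N,\cR_{\ol X})$. The colimit
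over $N$ gives
\[
R\Gamma_c(X_{\et},\bF_p)^\vee\simeq
\operatorname{Cone}\big(C-1:\cR(X)\to\cR(X)\big).
\]
For $U$ as in (1) with $\delta(U)=n$, we have $\cR(U)\simeq\Omega^n(U)[n]$.
This proves (1), first for $\nu=1$ and then for all $\nu$ by d\'evissage.

We also see that \eqref{niveau} has just two rows. Their terms are the cokernel
and the kernel of $C-1$ on $\Omega^a_{\kappa(x)}$, namely
$H^{a+1}(\kappa(x),\bZ/p(a))$ and $K^M_a(\kappa(x))/p$. The differential at $x$
can be computed on the normalization of $\ol{\{x\}}$ and then pushed forward.
At a given prime divisor, every class modulo $C-1$ is represented by a form
with a logarithmic pole. On such forms the differential is, with the usual
signs, the Poincar\'e residue followed by the trace of forms. These two maps
commute with $C$ and with \'etale base change. On logarithmic forms they induce
the tame symbol and the norm, respectively. So they induce Kato's residue and
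corestriction, which are defined from the tame symbol and the norm by
sheafification (see \cite{JSS}, \S0 and the Appendix). This proves (2) for
$\nu=1$, with $KC(X,\bF_p)=\cR(X)/(C-1)$.

\medskip\noindent
{\bf Step 2.} We treat the row $b=1$ for general $\nu$. Let $\cM$ and $\cK$ be
the Gersten complex and the Kato complex of $\ol X$ modulo $p^\nu$, viewed as
complexes of flasque Zariski sheaves. The Artin--Schreier--Witt symbol gives a
map of complexes
\[
W_\nu(I)\otimes\cM\longrightarrow\cK,\qquad w\otimes\sigma\longmapsto[w,\sigma),
\]
by the projection formula and the rule
$\partial[w,\sigma)=[\ol w,\partial\sigma)$ for integral $w$. It kills
$(F-1)W_\nu(I)$ and the part of $\cM$ supported on $\ol X-X$. The sum of the
invariants at closed points is a map of complexes
$\Gamma_{\ol X_s}\cK\to\bZ/p^\nu$, by the reciprocity law for global function
fields. Since $j_!\bZ/p^\nu$ is the fibre of $F-1$ on $W_\nu(I)$ in the \'etale
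topology, we obtain
\[
\cM(X)[1]\longrightarrow R\Gamma_c(X_{\et},\bZ/p^\nu)^\vee,
\]
compatibly with localization, extension of constants and change of $\nu$.

For $\nu=1$ the symbol is $w\dlog\sigma\in\cR$ modulo $C-1$. The trace
$\Gamma_{\ol X_s}\cR\to\bF_p$ of duality is $C$-invariant and is the field
trace on socles, so it induces the sum of invariants. Thus
$K^M_a(\kappa(x))/p\to\He_{a+1}(x,\bF_p)$ is the isomorphism of Step 1. As
$\He_{a+2}(x,\bF_p)=0$, induction on $\nu$ shows that
$K^M_a(\kappa(x))/p^\nu\to\He_{a+1}(x,\bZ/p^\nu)$ is bijective.

\medskip\noindent
{\bf Step 3.} We treat the row $b=0$. We claim that $C-1$ is surjective on
$\Omega^a_{\kappa(x)}\otimes\ol\bF_p$. By Step 1, $\Omega^a_{\kappa(x)}$ is a
union of $C$-stable finite $R$-modules $M$. Put $N:=M^\vee\otimes\ol\bF_p$,
with the dual Frobenius action. A fixed vector $\xi\in N$ satisfies
$\fm\xi\subset N_{\nil}$. So the fixed vectors embed into the
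finite-dimensional socle of $N/N_{\nil}$, and they form a finite group. For a
finite field $k$, the cokernel of $C-1$ on $M\otimes k$ is dual to the group of
fixed vectors defined over $k$. For large $k$ the trace maps between these
groups are multiplication by the degree. The colimit of the cokernels is
therefore zero, as claimed.

By d\'evissage, both $\He_a(x_k,\bZ/p^\nu)$ and
$H^{a+1}(\kappa(x)\otimes k,\bZ/p^\nu(a))$ vanish in the colimit over $k$. The
Hochschild--Serre sequence for $\ol\bF_p/\bF_p$ and Step 2 now identify both
the row $b=0$ and $KC(X,\bZ/p^\nu)$ with the complex obtained by applying
$H^1(\bF_p,-)$ termwise to $\varinjlim_k\cM(X_k)$.
\end{proof}

\section{Equivariant toroidal compactifications}\label{sec4}

A scheme $Y$ with a dense open subset $Y^\circ$ is a \emph{toroidal pair} if it
is log regular for the \'etale log structure defined by $Y^\circ$. We use the
following facts (\cite{Ka2}, \cite{Ni}, \cite{ILO}, VI).
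\begin{enumerate}
\item[(T1)] Such a $Y$ is normal and Cohen--Macaulay. The notion is \'etale
local and stable under regular base change.
\item[(T2)] The normalized blow-up of a fractional ideal generated by units of
$Y^\circ$ is toroidal. So a rational map to projective space given by such
units becomes a morphism. If a finite group acts, we keep the action by blowing
up the product of the conjugate ideals.
\item[(T3)] A stable pointed curve over $Y$ which is smooth over $Y^\circ$ is
toroidal, its open part being the complement of the sections over $Y^\circ$.
\item[(T4)] After a projective modification which does not change $Y^\circ$,
the scheme $Y$ is regular and $Y-Y^\circ$ is a simple normal crossings divisor.
\end{enumerate}
The next proof combines de Jong's curve fibrations \cite{dJ} with Gabber's
method of algebraizing one variable at a time (\cite{ILO}, V).

\begin{prop}\label{alt}
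Let $U\in\cS$ be integral with function field $K$, and let $K'/K$ be finite.
There exist a dense open $U'\subset U$, a finite normal extension $K''/K$
containing $K'$, and a toroidal pair $(Y,Y^\circ)$ with the following
properties. The scheme $Y$ is projective over $S$, its open part $Y^\circ$ is
the normalization of $U'$ in $K''$, and the action of $\Aut(K''/K)$ extends to
$Y$.
\end{prop}

\begin{proof}
We use induction on $n=\delta(U)$, for all $r$ at once. The case $n=0$ is
trivial. We may shrink $U$, enlarge $K'$, and replace $K$ by a subfield over
which it is finite. Let $\mathfrak p\subset R$ be the image of the generic
point of $U$.

\medskip\noindent
{\bf Case 1.} Assume that $K$ is transcendental over $\kappa(\mathfrak p)$. We
may suppose that $K=K_0(x)$, and that $U$ is the complement in
$\mathbb P^1_{U_0}$ of a divisor finite over $U_0$, where $U_0\in\cS$ is a
model of $K_0$. After enlarging $K'$ and this divisor, $K'/K$ is normal and
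$K'$ is the function field of a smooth projective geometrically connected curve
over a finite normal extension $K'_0/K_0$. We may also assume that the points
over the divisor are rational and at least three in number.

There is a projective $\bF_p$-scheme $M$ mapping onto the moduli stack of
stable pointed curves of this type (\cite{dJ}, 2.24). After enlarging $K'_0$,
our curve comes from a point of $M(K'_0)$. Shrink $U_0$ so that the following
hold over its normalization in $K'_0$: the non-zero projective coordinates of
this point are units, the induced curve is smooth, and the complement of its
sections is the normalization of $U$ in $K'$.

The induction hypothesis for $U_0$ and $K'_0$ gives $U'_0$, $K''_0$ and $Y_0$.
By (T2) we may assume that $Y_0$ maps to $M$. Let $Y$ be the induced stable
curve over $Y_0$, which is toroidal by (T3). Put $K'':=K'K''_0$, and let $U'$
be the part of $U$ over $U'_0$. The group $\Aut(K''/K)$ acts on $Y_0$, and
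compatibly on the generic fibre of $Y$, permuting the marked points. The
isomorphism scheme of two stable pointed curves is finite over the base, and
$Y_0$ is normal. Hence the action extends to $Y$.

\medskip\noindent
{\bf Case 2.} Assume that $K$ is finite over $\kappa(\mathfrak p)$. By Noether
normalization of $R/\mathfrak p$, we may suppose that $K=\Frac(R)$ and $r=n$.
Replacing $R$ by some $R^{1/p^j}$, we may suppose that $K'/K$ is Galois. Choose
$0\ne g\in\fm$ such that $\Spec R[1/g]\subset U$ and $K'$ is unramified over
$R[1/g]$. After a change of variables and multiplication by a unit, $g$ is a
Weierstrass polynomial in $t_n$ over $R_0:=\bF_p[[t_1,\dots,t_{n-1}]]$.

Then $R$ is the $g$-adic completion of the henselization of $R_0[t_n]$ at the
origin. By Remark \ref{known} (4), the extension $K'/K$ descends to a Galois
extension $K'_1/K_1$, where $K_1$ is the function field of a connected affine
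\'etale neighbourhood $Q$ of the origin. Let $\ol Q$ be a projective closure of
$Q$ over $R_0$. Apply Case 1 over $R_0$ to a small open subset of $Q[1/g]$ and
to $K'_1$. We get $U'_1$, $K''_1$ and $Y_1$, and by (T2) we may assume that
$Y_1$ maps to $\ol Q$.

The morphism $S\to\ol Q$ is regular. So $Y_1\times_{\ol Q}S$ is toroidal and
projective over $S$, and its open part is finite over the inverse image $U'$ of
$U'_1$. Let $Y$ be one of its connected components. Its function field $K''$ is
a factor of $K''_1\otimes_{K_1}K$. Hence $K''$ is normal over $K$ and contains
$K'$, and $\Aut(K''/K)$ is the stabilizer of $Y$ in $\Aut(K''_1/K_1)$.
\end{proof}

\section{Key results on hypersurface sections}\label{sec5}

We call $(W,D)$ a \emph{good pair} of dimension $d$ if $W$ is regular,
projective over $S$ and of pure dimension $d$, if $D$ is a simple normal
crossings divisor, and if the closed fibre of each non-vertical component of
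$W$ is a union of components of $D$.

\begin{lem}\label{key}
Let $(W,D)$ be a good pair of dimension $d$. For every sufficiently large
finite field $k$, there is a regular divisor $H\subset W_k$ such that
$(H,D_k\cap H)$ is a good pair and $V:=W_k-(D_k\cup H)$ has the following
properties.
\begin{enumerate}
\item $\He_a(V,\bZ/\ell^\nu)=\Ha_a(V,\bZ/\ell^\nu)=0$ for all $a<d$ and all
$\nu$.
\item $\theta:\He_d(V,\QZ)\to\Ha_d(V,\QZ)$ is bijective.
\end{enumerate}
\end{lem}

Before proving this lemma, we record the consequence needed in \S\ref{sec6}.

\begin{cor}\label{keycor}
Let $(W,D)$ be a good pair of dimension $n+1$, and put $W^\circ:=W-D$. After
two extensions of constants of degree prime to $\ell$, there is a closed subset
$T\subset W^\circ$ with $\delta(T)<n$ and the following properties.
\begin{enumerate}
\item $\Ha_a(T,\bZ/\ell^\nu)\to\Ha_a(W^\circ,\bZ/\ell^\nu)$ is surjective for
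$a<n$.
\item The restriction to $W^\circ-T$ of every class in $\Ha_n(W^\circ,\QZ)$
lies in the image of $\theta$.
\item The kernel of $\theta$ on $\He_n(W^\circ,\QZ)$ lies in the image of
$\He_n(T,\QZ)$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma \ref{key} to $(W,D)$ to get $H$, and then to $(H,D\cap H)$ to get
$H'\subset H$. Put $H^\circ:=H-D$ and $T:=H'-D$. By Lemma \ref{key} (1), in
both theories the push-forward from $H^\circ$ to $W^\circ$ is surjective in
degrees $\le n$, and that from $T$ to $H^\circ$ is surjective in degrees $<n$.
This proves (1). Together with Lemma \ref{key} (2) for $H^\circ-T$, it also
proves (2).

For (3), lift the given class to $\beta\in\He_n(H^\circ,\QZ)$. Then
$\theta(\beta)$ vanishes on $W^\circ$, so it is the boundary of a class on
$W^\circ-H^\circ$. By Lemma \ref{key} (2), that class is $\theta(\gamma)$ for
some $\gamma\in\He_{n+1}(W^\circ-H^\circ,\QZ)$. Replacing $\beta$ by
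$\beta-\partial\gamma$, we may assume $\theta(\beta)=0$. Now $\beta$ vanishes
on $H^\circ-T$, again by Lemma \ref{key} (2). So it comes from $T$.
\end{proof}

For $\ell=p$, the proof of Lemma \ref{key} rests on the following statement.

\begin{lem}\label{frob}
Let $X$ be regular, connected, non-vertical and projective over $S$, of
dimension $d$. Let $L$ be a sufficiently high power of an ample line bundle,
and let $g_1,\dots,g_e$ generate the $R$-module $H^0(X,L)$. There is a non-zero
polynomial $u\in\bF_p[c_1,\dots,c_e]$ with the following property. If $k$ is a
finite field and $c\in k^e$ satisfies $u(c)\ne0$, then the divisor
$H\subset X_k$ of $h=\sum c_ig_i$ satisfies $\He_d(X_k-H,\bF_p)=0$.
\end{lem}

\begin{proof}
Put $\omega:=\Omega^d_X$, $M:=H^0(X,\omega\otimes L)$ and
$N:=H^d_{X_s}(X,L^{-1})=M^\vee$. By duality and Serre vanishing,
$H^{d-1}_{X_s}(X,L^{-1})=0$. For general $c$, the section $h$ is non-zero on
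each component of $X_k$. Artin--Schreier theory then identifies
$H^d_c((X_k-H)_{\et},\bF_p)$ with the group of fixed vectors of
\[
\phi:=h^{p-1}F:N\otimes k\longrightarrow N\otimes k .
\]
Here tensor products are over $\bF_p$, and $F$ acts on both factors. We must
show that $\phi$ has no non-zero fixed vector. Let $\Pi$ be the set of
monomials of degree $p-1$ in the $g_i$. For $g\in\Pi$, the operator $gF$ on $N$
is dual to $y\mapsto C(gy)$ on $M$.

\medskip\noindent
{\bf Step 1.} \emph{A finite subgroup $N_0\subset N$ which is stable under $gF$
for all $g\in\Pi$ is zero.}

Define ideals by $\fa_0:=\fm\cO_X$ and
$\fa_{i+1}\omega:=C(F_*(\fa_i\omega))$. As $X$ is regular, $\fa_i$ is the
smallest ideal whose $p^i$-th Frobenius power contains $\fa_0$. Since
$\fa_0\ne0$, we have $\fa_i=\cO_X$ for large $i$. Only finitely many ideals
occur. So if $L$ is a high enough power, then for all $i$
\begin{gather*}
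\fm M=H^0(X,\fa_0\omega\otimes L),\\
\sum_{g\in\Pi}C\big(g\,H^0(X,\fa_i\omega\otimes L)\big)
=H^0(X,\fa_{i+1}\omega\otimes L).
\end{gather*}
Taking $i$ large, we see that the operators $gF$ have no common kernel on $N$.

We may replace $N_0$ by the finite submodule $RN_0$, which is still stable. If
$a\in R$ and $a^pN_0=0$, then $gF(aN_0)=0$ for all $g$, so $aN_0=0$. Hence
$\fm N_0=0$. The annihilator of $N_0$ in $M$ thus contains $\fm M$, and it is
stable under all the maps $y\mapsto C(gy)$. By the displayed equalities it is
all of $M$.

\medskip\noindent
{\bf Step 2.} \emph{Let the $c_i$ be indeterminates, and let $\Omega$ be an
algebraic closure of $\bF_p(c)$. Then $\phi$ has no non-zero fixed vector in
$N\otimes\Omega$.}

Let $\xi=\sum_i\xi_i\otimes\lambda_i$ be fixed, with the $\lambda_i$ linearly
independent over $\bF_p$. Since $\xi=\phi^j\xi$ for all $j$, we can take the
$\lambda_i$ separable over $\bF_p(c)$. The derivations
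$\partial/\partial c_i$ extend to the separable closure and kill $p$-th powers.
Applying $p-1$ of them to $\xi=h^{p-1}F\xi$ gives
\[
\frac{\partial^{p-1}\xi}{\partial c_{i_1}\dotsm\partial c_{i_{p-1}}}
=(p-1)!\sum_ig_{i_1}\dotsm g_{i_{p-1}}F(\xi_i)\otimes\lambda_i^p .
\]
The left side lies in $N_0\otimes\Omega$, where $N_0$ is the $\bF_p$-span of
the $\xi_i$. The $\lambda_i^p$ are linearly independent over $\bF_p$. So $N_0$
is stable under all $gF$, and $\xi=0$ by Step 1.

\medskip\noindent
{\bf Step 3.} \emph{There is $j\ge1$ such that, for all
$\xi\in N\otimes\Omega$,}
\begin{equation}\label{cond}
\phi^j(t_i\phi^j\xi)=0\ \text{ for all $i$}\quad\Longrightarrow\quad
\phi^j\xi=0 .
\end{equation}

Let $\ol N$ be the quotient of $N\otimes\Omega$ by $(N\otimes\Omega)_{\nil}$.
It is artinian over $\Omega[[t]]$, and $\phi$ is injective on it. The
submodules $\Sigma_j:=\{\xi\in\ol N\mid\fm\phi^j\xi=0\}$ decrease with $j$,
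because $\phi(a\phi^j\xi)=a^p\phi^{j+1}\xi$. So they stabilize at a submodule
$\Sigma$. This is a finite-dimensional $\Omega$-vector space on which $\phi$
acts injectively. If it were non-zero, it would contain a non-zero fixed
vector. That vector would lift to a fixed vector of $N\otimes\Omega$, since
$1-\phi$ is bijective on the nilpotent part, contradicting Step 2. Hence
$\Sigma_j=0$ for large $j$, and \eqref{cond} follows from Remark
\ref{known} (5).

\medskip\noindent
{\bf Step 4.} We specialize \eqref{cond}. Put $q:=p^j$,
$B:=\bF_p[c_1^{1/q^2},\dots,c_e^{1/q^2}]$, $h_1:=\sum c_i^{1/q}g_i$ and
$h_2:=\sum c_i^{1/q^2}g_i$. Consider the $R\otimes B$-submodules
\begin{align*}
M_1&:=(C^j\otimes1)\big(h_1^{q-1}(M\otimes B)\big),\\
M_2&:=\sum_i(C^{2j}\otimes1)\big(t_i^q\,h_2^{q^2-1}(M\otimes B)\big)
\end{align*}
of $M\otimes B$. For a map from $B$ to a perfect field $k$, their annihilators
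in $N\otimes k$ are $\ker\phi^j$ and $\bigcap_i\ker(\phi^jt_i\phi^j)$,
respectively. By Step 3 and Matlis duality, $M_1$ is contained in $M_2$ after
extension of scalars to $\Omega[[t]]$. This ring is faithfully flat over the
localization of $R\otimes B$ at $\fm\otimes B$. So $u'M_1\subset M_2$ for some
$u'\in R\otimes B$ whose image $\ol{u'}\in B$ is non-zero.

Take $u$ divisible by $\ol{u'}^{\,q^2}$. If $c\in k^e$ and $u(c)\ne0$, then
$u'$ becomes a unit of $R\otimes k$, so \eqref{cond} holds in $N\otimes k$.
Since $\phi^jt_i\phi^j=t_i^q\phi^{2j}$, it implies
$\ker\phi^{2j}=\ker\phi^j$, and hence $(N\otimes k)_{\nil}=\ker\phi^j$. Now let
$\xi\in N\otimes k$ be fixed. We have $\phi^a(t_i\xi)=t_i^{p^a}\xi=0$ for large
$a$. Therefore $\phi^j(t_i\phi^j\xi)=\phi^j(t_i\xi)=0$, and \eqref{cond} gives
$\xi=0$.
\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{key}}]
A \emph{stratum} is a connected component of $W$ or of an intersection of
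components of $D$. Take a high power $L$ of an ample line bundle and generators
$g_i$ of $H^0(W,L)$. They generate the sections of $L$ on each stratum. Let $H$
be the divisor of $\sum c_ig_i$. For large $k$ we can choose $c$ so that $H$ is
transversal to all vertical strata, by Bertini's theorem, and so that Lemma
\ref{frob} applies to all non-vertical strata. The smallest stratum through a
closed point of $W$ is vertical. Hence $D_k+H$ has simple normal crossings at
all closed points, and so everywhere. In particular $(H,D_k\cap H)$ is good. We
now omit $k$ from the notation.

We prove (1) and (2) more generally for $V=X-(D'\cup H)$. Here $X$ is any
stratum, $d$ now denotes its dimension, and $D'$ is a union of components of
$D$ not containing $X$. As $V$ is affine, Lemma \ref{etale} (1) gives the
\'etale part of (1). We use induction on the number of components of $D'$.

Suppose $D'=D''\cup D_1$ with $D_1$ a component, and put $V'':=X-(D''\cup H)$
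and $V_1:=V''\cap D_1$. Then (1) for $V$ follows by localization. With
coefficients $\QZ$, we have exact sequences
\begin{gather*}
\He_d(V'')\to\He_d(V)\to\He_{d-1}(V_1)\to0,\\
0\to\Ha_d(V'')\to\Ha_d(V)\to\Ha_{d-1}(V_1)\to0,
\end{gather*}
where the left zero comes from Lemma \ref{top} (1). This gives (2) for $V$. It
remains to treat $V=X-H$.

Assume first that $X$ is not vertical. Then no component of $X\cap H$ is
vertical, so $\Ha_*(V)=0$ by Lemma \ref{top} (2). We must show
$\He_d(V,\bF_\ell)=0$. For $\ell=p$ this is Lemma \ref{frob}. Let $\ell\ne p$.
The reduced closed fibre $Y$ of $X$ is a simple normal crossings divisor
transversal to $H$. By purity, the derived direct image of $\bF_\ell(d)$ under
$V\hookrightarrow X$ commutes with restriction to each intersection of
components of $Y$. By Mayer--Vietoris it commutes with restriction to $Y$. So
\eqref{pd} and proper base change give
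\[
\He_d(V,\bF_\ell)=H^{d+1}((Y-H)_{\et},\bF_\ell(d)).
\]
This is zero, since $Y-H$ is affine of dimension $d-1$ over a finite field.

Assume now that $X$ is vertical; here we argue as in \cite{JS}. The case $d=0$
is clear. For $d\ge1$, the group $\He_d(V,\QZ)$ is dual to the finitely
generated module $H^d_c(V_{\et},\bZ_\ell)$, which is torsion-free by Lemma
\ref{etale} (1). The geometric cohomology $H^i_c(\ol V,\bQ_\ell)$ vanishes for
$i<d$, and there is an exact sequence
\[
H^{d-1}(\ol{X\cap H},\bQ_\ell)\to H^d_c(\ol V,\bQ_\ell)\to H^d(\ol X,\bQ_\ell).
\]
If $d\ge2$, then Remark \ref{known} (3) gives $\He_d(V,\QZ)=0$. Moreover
$X\cap H$ is connected, so $\Ha_*(V)=0$ by Lemma \ref{top} (2). If $d=1$, then
$H^1(X_{\et},\bZ_\ell)$ comes from the field of constants, and so it injects
into $H^1((X\cap H)_{\et},\bZ_\ell)$. Hence both groups in (2) are the kernel
of the sum map $(\QZ)^{X\cap H}\to\QZ$, and $\Ha_0(V)=0$.
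\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

\begin{prop}\label{generic}
Let $x$ be a point of a scheme in $\cS$, and put $n:=\delta(x)$. Then
$\Ha_a(x,\bZ/\ell^\nu)=0$ for $a\ne n$, and
$\theta:\He_n(x,\bZ/\ell^\nu)\to\Ha_n(x,\bZ/\ell^\nu)$ is bijective.
\end{prop}

This implies Theorem \ref{main}, for which we may assume $m=\ell^\nu$. The
spectral sequence \eqref{niveau} for $\Ha$ is then concentrated in the row
$b=0$, and this row is isomorphic to $KC(X,\bZ/m)$ by Lemma \ref{etale} (2).

\begin{proof}
The vanishing for $a>n$ is Lemma \ref{top} (1). It shows that
$\Ha_n(x,\bZ/\ell^\nu)$ is the $\ell^\nu$-torsion of $\Ha_n(x,\QZ)$. By Lemma
\ref{etale} (3), we may therefore prove the bijectivity with coefficients
$\QZ$. Let $U$ be a dense affine regular open subset of $\ol{\{x\}}$ on which
each $t_i$ is zero or a unit. We must show that the following hold after
restriction to a smaller dense open subset.
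\begin{enumerate}
\item[(a)] A given class in $\Ha_a(U,\bZ/\ell^\nu)$ with $a<n$ vanishes.
\item[(b)] A given class in $\Ha_n(U,\QZ)$ lies in the image of $\theta$.
\item[(c)] A given class in $\He_n(U,\QZ)$ killed by $\theta$ vanishes.
\end{enumerate}
For an extension $k/\bF_p$ of degree prime to $\ell$, push-forward identifies
the Galois invariants of the homology of $U_k$ with the homology of $U$, in
both theories. So we are free to make such extensions of constants.

Take $U'$, $K''$ and $(Y,Y^\circ)$ as in Proposition \ref{alt}, and put
$G:=\Aut(K''/\kappa(x))$. By Remark \ref{known} (6), $G$ acts freely on a
smooth projective geometrically connected curve $Z$ over a finite field $k$ of
degree prime to $\ell$. The quotient map
\[
Y\times_{\bF_p}Z\longrightarrow(Y\times_{\bF_p}Z)/G
\]
is \'etale. So its target is toroidal and projective over $S$, with open part
$W^\circ:=(Y^\circ\times_{\bF_p}Z)/G$. If $U$ is not vertical, apply (T2) to
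the ideal generated by $\fm$. Then apply (T4). We obtain a good pair $(W,D)$ of
dimension $n+1$ with $W-D=W^\circ$.

Extend the constants to $k$, and further as in Corollary \ref{keycor}. By Lemma
\ref{top} (3), the proper map $\rho:W^\circ\to U'$ induces an isomorphism
\[
\rho_*:\Ha_*(W^\circ)\simeq\Ha_*(U').
\]
Let $T$ be as in Corollary \ref{keycor}. Since $\delta(T)<n$, the open subset
$U'-\rho(T)$ is dense. On it, (a) and (b) follow from Corollary \ref{keycor}
(1) and (2) by push-forward.

For (c), let $\alpha$ be the given class. The group $\He_n(U,\QZ)$ is divisible
by Lemma \ref{etale} (1). A closed point $z\in Z$ gives a finite surjective map
$Y^\circ\times z\to U'$ which factors through $\rho$. It is flat, because its
source is Cohen--Macaulay and its target is regular. By the trace map, the
cokernel of its push-forward on $\He_n$ is killed by its degree. Hence
$\alpha|_{U'}=\rho_*\beta$ for some $\beta\in\He_n(W^\circ,\QZ)$. We have
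$\theta(\beta)=0$, since $\rho_*$ is injective on $\Ha_n$. By Corollary
\ref{keycor} (3), $\beta$ comes from $T$. So $\alpha$ vanishes on
$U'-\rho(T)$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{hasse}}]
Assertion (1) follows from Theorem \ref{main} and Lemma \ref{top} (2).

For (2), put $\Lambda=\bZ/m$ and let $\alpha$ be a class all of whose residues
vanish. For every normal projective model $X$ of $K$ it lies in
$KH_n(X,\Lambda)=\Ha_n(X,\Lambda)$, compatibly with push-forward. So it
suffices to show that $\varinjlim_XH^n_c(X^{\an},\Lambda)=0$.

Let $\mathfrak Z=\varprojlim X$ be the Riemann--Zariski space. A quasi-compact
open subset of $\mathfrak Z$ is the limit of open subsets $X'\subset X$. The
rule assigning to it $\varinjlim R\Gamma(X'^\beth,\Lambda)$ satisfies Zariski
descent. Its stalks are $\Lambda$ by Lemma \ref{beth} (1), since the local
rings of $\mathfrak Z$ are valuation rings. As $\mathfrak Z$ is irreducible,
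its value on every non-empty quasi-compact open subset is $\Lambda$. Apply this
to $\mathfrak Z$ and to the inverse image of $S-\{s\}$. We find that
$\varinjlim_XR\Gamma_c(X^{\an},\Lambda)$ is either zero or $\Lambda$ in degree
zero. Since $n\ge1$, this proves (2).
\end{proof}

\end{document}
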